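# Symbol Extensions and the Uncomputability of Two User Gaussian Interference Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The capacities of Gaussian point-to-point, multiple access and broadcast channels with vector inputs can be computed by optimizing over covariance matrices. We show that no computable characterization exists for the Gaussian interference channel, already with 2 users. No algorithm can approximate its sum capacity to within one nat. This holds at arbitrarily low SNR per carrier, with weak interference, on channels that are parallel except for an arbitrarily small amount of inter-carrier interference on one direct link. The proof rests on an asymptotically tight outerbound, valid for all codes, that reduces the capacity to a beamforming problem over symbol extensions of unbounded length. As a byproduct, we find that no algorithmically generated family of outerbounds is tight for the 2 user channel.

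## I. Introduction

Cadambe and Jafar [1] showed that parallel Gaussian interference channels with 3 users cannot in general be coded one carrier at a time. They ended with two questions. Does the same happen with 2 users? And what does inseparability imply for the existence of single-letter capacity characterizations? Sankar, Shang, Erkip and Poor [2] answered the first question by showing that 2 user channels can be inseparable. This paper addresses the second question for 2 users.

Much of what is known about the 2 user Gaussian channel suggests that a formula should exist. Han-Kobayashi coding with Gaussian inputs is within one bit of the capacity region of the single-carrier channel [3]. For vector inputs, it is within a gap that depends only on the number of antennas [4]. Treating interference as noise achieves the sum capacity in the noisy interference regime [5]–[7], which Tan and Jafar recently enlarged [8]. On a single carrier, correlating Gaussian inputs over time does not enlarge the Han-Kobayashi region [9]. Non-Gaussian inputs can help [10], but this does not rule out some other formula. The limiting expression of Ahlswede [11] is exact, but comes with no bound on the blocklength needed to evaluate it.

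Negative results are known for other models. Li [12] proved that network coding is undecidable. A recent preprint [13] proves uncomputability for memoryless Gaussian networks. It also reviews corresponding results for discrete memoryless channels, including Peng's result for the one-sided interference channel. In a discrete channel the transition law can be designed freely, and in a large network constraints can be spread over many nodes. The 2 user Gaussian channel offers only four matrices. To our knowledge, the computability of its capacity was open.

Our main result is that the sum capacity of the 2 user Gaussian interference channel with vector inputs cannot be approximated by any algorithm. In particular, the gap of any computable approximation, such as that of [4], must be unbounded as the number of antennas grows. The dimension of the input is part of the problem instance. We make no such claim for the single-carrier channel.

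The proof perturbs a one-sided channel with unit cross gain. On that channel, the two users can divide the signal space in any way without changing the sum rate. We show that the perturbation selects the best division through a quadratic optimization over matrices of unbounded size, and that non-Gaussian codes do no better at this order. We then embed a nonlocal game in the optimization and apply $\mathrm{MIP}^*=\mathrm{RE}$ [14], [15]. The use of Gaussian couplings to bound interference entropies comes from Polyanskiy and Wu [16]. The idea that the blocklength can carry a hidden structure of unknown size also appears in [17].

As a byproduct, we obtain a limitation on all computable outerbounds. We also obtain a 2 user parallel channel on which the mechanism of [1], beamforming across carriers with interference treated as noise, outperforms every separate coding scheme.

We begin with the channel model and the capacity expansion.

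## II. The Gaussian 2 User Interference Channel

The channel has $M$ real carriers, or antennas, and is described by
$$Y_i=H_{i1}X_1+H_{i2}X_2+Z_i,\qquad i=1,2.$$
The $M\times M$ matrices $H_{ij}$ are constant and known to all nodes. The noise $Z_i\sim\mathcal N(0,I)$ is independent across channel uses. The channel is *parallel* if all four matrices are diagonal. Off-diagonal entries represent inter-carrier interference (ICI).

Transmitter $i$ maps an independent uniform message for receiver $i$ to a codeword. As in [1], the expected total power of the two transmitters is at most $\mathrm{SNR}$ per channel use. The sum capacity $C_\Sigma$ is defined under vanishing average error probability, in nats per vector channel use.

We write $\tau(X)$ for the trace of $X$ divided by its size, and $\|X\|$ for the operator norm. We also set $\|X\|_1=\tau(|X|)$ and $\|X\|_2^2=\tau(X^TX)$. Over $n$ channel uses, an $M\times M$ matrix is identified with its Kronecker product with $I_n$, and $N=Mn$.

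Fix a diagonal matrix $A\succeq I$, a diagonal matrix $S$ and a symmetric matrix $L$. For small $P>0$, put
$$\delta=P^3,\qquad c=1-\tfrac12\delta^2,\qquad B=I+\tfrac12\delta^2PL,\qquad \Lambda=(I+PA)^{-1}.$$
Consider the channel
$$\begin{aligned}Y_1&=BU_1+cU_2+Z_1,\\ Y_2&=\delta SU_1+U_2+Z_2,\end{aligned}\qquad U_i=\Lambda^{-1/2}X_i,\qquad \mathrm{SNR}=\operatorname{tr}(P\Lambda A).\tag{1}$$
For an $N\times N$ symmetric matrix $K$ with $0\preceq K\preceq A$, define
$$v(K)=\tau\big[K(A-K)-SKS(A-K)+LK\big],\qquad V=\sup_{n\ge1}\ \max_K\ v(K).\tag{2}$$
Note that $V\ge v(0)=0$.

All constants in $O(\cdot)$, and the threshold below which $P$ is "small", are computable from $M$ and an upper bound on the entries of $A,S,L$. They never depend on $n$. A matrix is $O(x)$ if its operator norm is $O(x)$, and $O_1(x)$ if its $\|\cdot\|_1$ norm is.

**Theorem 1.** *The sum capacity of the channel (1) satisfies*
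$$C_\Sigma=\frac12\log\det(I+PA)+\frac M2\,V P^8+O(P^9).$$

Two lemmas are needed for the converse. Let $\gamma$ be the standard Gaussian law on $\mathbb R^N$, and let $Z\sim\gamma$ be independent of the inputs. For a zero-mean, finitely supported vector $U$, define
$$J(U)=h(U+Z)-h(Z),\qquad \Phi(U)=D(U+Z\,\|\,\gamma)=\tfrac12\mathbb E|U|^2-J(U).$$

**Lemma 1.**

*(a) If $U,U'$ are independent, then $J(U+U')\le J(U)+J(U')$ and $\Phi(U)\le\Phi(U+U')$.*

*(b) Let $T=\operatorname{Cov}(U)$ and $\Delta=D(U+Z\,\|\,\mathcal N(0,I+PA))$. If $\|R\|\le1$, then*
$$\Phi(RU)\le\Delta+\tfrac12P\|A\|\,\|R\|^4\operatorname{tr}T .$$

*Proof.* (a) With $Y=U+U'+Z$, independence gives $I(U,U';Y)\le I(U;Y|U')+I(U';Y|U)$. Second moments add, so $\Phi(U+U')\ge\Phi(U)+\Phi(U')\ge\Phi(U)$.

(b) Multiply $U+Z$ by $R$ and add independent Gaussian noise with covariance $I-RR^T$. The result has the law of $RU+Z$. The same operation takes $\mathcal N(0,I+PA)$ to $\mathcal N(0,I+E)$, where $E=PRAR^T$. Data processing gives $D(RU+Z\|\mathcal N(0,I+E))\le\Delta$. Changing the reference law to $\gamma$ adds
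$$\tfrac12\operatorname{tr}\big[E(I+E)^{-1}(I+RTR^T)\big]-\tfrac12\log\det(I+E).$$
Since $x/(1+x)\le\log(1+x)$, this is at most $\frac12\|E\|\,\|R\|^2\operatorname{tr}T$. ∎

The second lemma is the key step. It bounds the effect of a weak interferer $\rho W$ through second moments, with an error of order $\rho^3$ per dimension.

**Lemma 2.** *Let $X,W$ be independent, zero-mean and finitely supported, and let $c,\rho\in(0,1)$. Put $K_W=\operatorname{Cov}(W)$ and $Q=\mathbb E\operatorname{Cov}(X\mid X+Z)$. There is a matrix $\Gamma$ with $0\preceq\Gamma\preceq4I+2K_W$ and $\operatorname{tr}\Gamma\le2\Phi(W)$ such that*
$$\begin{aligned}h\big(X+c(\rho W+Z)\big)-h(X+Z)\le{}&\tfrac12\big[c^2(N+\rho^2\operatorname{tr}K_W)-N\big]+(1-c)\operatorname{tr}Q\\&-\tfrac12c\rho^2\operatorname{tr}\big[Q(K_W-\Gamma)\big]+\rho^3\sqrt{\mathbb E|X|^2\operatorname{tr}\Gamma}.\end{aligned}$$

*Proof.* Talagrand's inequality [18] states that the squared quadratic Wasserstein distance from a law $\nu$ to $\gamma$ is at most $2D(\nu\|\gamma)$. So there is a pair $(Z_0,\Xi)$ with the following properties: $Z_0\sim\gamma$, the sum $Z_0+\Xi$ has the law of $W+Z$, and $\mathbb E|\Xi|^2\le2\Phi(W)$.

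Let $\Gamma=\mathbb E\,\Xi\Xi^T$. Writing $\Xi=(Z_0+\Xi)-Z_0$ gives $\Gamma\preceq2(I+K_W)+2I$. Computing the covariance of $Z_0+\Xi$ gives
$$\mathbb E[Z_0\Xi^T+\Xi Z_0^T]=K_W-\Gamma.\tag{3}$$

Take $X$, $(Z_0,\Xi)$ and $Z'\sim\gamma$ independent, and realize the noise as $Z=\rho Z_0+\sqrt{1-\rho^2}\,Z'$. Put
$$Y=X+Z,\qquad \tilde Y=X+c(Z+\rho\Xi).$$
The entropies of $\tilde Y$ and $Y$ are the two in the statement.

Let $p$ be the density of $Y$. Then $-\log p(y)=\frac N2\log2\pi+\frac12|y|^2-f(y)$, where
$$f(y)=\log\mathbb E\exp\big(\langle y,X\rangle-\tfrac12|X|^2\big).$$
The function $f$ is convex. Its gradient is $m(y)=\mathbb E[X|Y=y]$ and its Hessian is $\operatorname{Cov}(X|Y=y)$. From $h(\tilde Y)\le-\mathbb E\log p(\tilde Y)$ and convexity,
$$h(\tilde Y)-h(Y)\le\tfrac12\big(\mathbb E|\tilde Y|^2-\mathbb E|Y|^2\big)+(1-c)\,\mathbb E\langle m(Y),Z\rangle-c\rho\,\mathbb E\langle m(Y),\Xi\rangle.\tag{4}$$

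We have $\mathbb E\,m(Y)=0$, and Gaussian integration by parts gives $\mathbb E[m(Y)Z^T]=Q$. Therefore
$$\mathbb E[m(Y)\mid Z]=QZ+r(Z),$$
where the Hermite expansion of $r$ starts in degree two and $\mathbb E|r(Z)|^2\le\mathbb E|X|^2$.

Conditioning on $Z_0$ multiplies a Hermite polynomial of degree $k$ in $Z$ by $\rho^k$. Since $X$ and $Z'$ are independent of $(Z_0,\Xi)$, the Cauchy-Schwarz inequality gives
$$\mathbb E\langle m(Y),\Xi\rangle\ge\rho\,\mathbb E\langle QZ_0,\Xi\rangle-\rho^2\sqrt{\mathbb E|X|^2\operatorname{tr}\Gamma}.$$
By (3), $\mathbb E\langle QZ_0,\Xi\rangle=\frac12\operatorname{tr}[Q(K_W-\Gamma)]$. Substituting in (4) proves the lemma. ∎

*Proof of Theorem 1.* Both directions lead to the expression
$$\Psi(K_1,K_2,Q)=P\,\tau(LK_1)-\tau(\Lambda K_2)+\tau\big[Q(I-SK_1S)\big].$$
For $0\preceq K\preceq A$, let $\bar K=A-K$ and $Q_K=P\bar K(I+P\bar K)^{-1}$. Using $\Lambda=I-PA+O(P^2)$ and $Q_K=P\bar K-P^2\bar K^2+O(P^3)$, we obtain
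$$\Psi(PK,P\bar K,Q_K)=P^2v(K)+O(P^3).\tag{5}$$

**Achievability.** Over blocks of $n$ channel uses, let $U_1,U_2$ be Gaussian with covariances $K_1=PK$ and $K_2=P\bar K$. This meets the power constraint. Treating interference as noise achieves a sum rate of $M/2$ times
$$\tau\big[\log(I+BK_1B+c^2K_2)-\log(I+c^2K_2)+\log(I+K_2+\delta^2SK_1S)-\log(I+\delta^2SK_1S)\big].$$
For $X\succeq0$ and symmetric $E$ with $\|E\|\le\frac12$,
$$\tau\log(I+X+E)=\tau\log(I+X)+\tau[(I+X)^{-1}E]+O(\|E\|^2).$$
Expand the four terms around $X=PA$, $K_2$, $K_2$ and $0$ respectively. The result is
$$\tau\log(I+PA)+\delta^2\Psi(PK,P\bar K,Q_K)+O(P^9).$$
Now use (5) and take the supremum over $n$ and $K$.

**Converse.** Let $U_1,U_2\in\mathbb R^N$ be the independent, finitely supported inputs of any code. Subtracting their means changes no mutual information and does not increase the power, so we assume zero means. Their covariances $K_1,K_2$ satisfy
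$$\tau\big[\Lambda(K_1+K_2-PA)\big]\le0,\tag{6}$$
and hence $\|K_i\|_1=O(P)$.

Let $\mathcal I=I(U_1;Y_1)+I(U_2;Y_2)$. By Fano's inequality, it suffices to find $K$ with $0\preceq K\preceq A$ and
$$\frac{2\mathcal I}N\le\tau\log(I+PA)+P^8v(K)+O(P^9).\tag{7}$$
We may assume that $2\mathcal I/N\ge\tau\log(I+PA)$, since otherwise $K=0$ works.

*Step 1: The users nearly fill the signal space of receiver 1.* Put $U=BU_1+cU_2$, and define $T$ and $\Delta$ for this $U$ as in Lemma 1(b). Then
$$\mathcal I=J(U)+\big[h(Y_2)-h(cU_2+Z)\big]-J(\delta SU_1).\tag{8}$$
The definition of $\Delta$ gives
$$\frac{2J(U)}N=\tau\log(I+PA)+\tau[\Lambda(T-PA)]-\frac{2\Delta}N.$$
We also have $T=K_1+K_2+\frac12\delta^2P(LK_1+K_1L)-\delta^2K_2+O_1(\delta^4)$. Together with (6), this yields
$$\frac{2J(U)}N\le\tau\log(I+PA)+\delta^2\big[P\tau(LK_1)-\tau(\Lambda K_2)\big]-\frac{2\Delta}N+O(P^9).\tag{9}$$

By Lemma 1(a), $\mathcal I\le J(U)+J(U_2)-J(cU_2)$. Since $h(cU_2+cZ)\le h(cU_2+Z)$, we have $J(U_2)-J(cU_2)\le-N\log c=O(\delta^2N)$. Comparing with (9) and our assumption on $\mathcal I$, we find
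$$\Delta=O(\delta^2N).\tag{10}$$

Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $\Lambda^{1/2}(I+T)\Lambda^{1/2}$. A Gaussian maximizes entropy for a given covariance, so
$$2\Delta\ge\sum_i(\lambda_i-1-\log\lambda_i)\ge\sum_i\frac{(\lambda_i-1)^2}{2(1+\lambda_i)}.$$
As $\sum_i\lambda_i=O(N)$, Cauchy-Schwarz gives $\sum_i|\lambda_i-1|=O(\delta N)$. Hence $K_1+K_2=PA+O_1(\delta)$.

Put $K_i'=(PA)^{-1/2}K_i(PA)^{-1/2}$ and $E_0=K_1'+K_2'-I$, so that $\|E_0\|_1=O(\delta/P)$. Let $\Pi$ be $K_1'$ with its eigenvalues above 1 replaced by 1. We have $K_1'-I\preceq E_0$, and the trace of the positive part is monotone. Thus $\|K_1'-\Pi\|_1\le\|E_0\|_1$. Setting $K=A^{1/2}\Pi A^{1/2}$, we get $0\preceq K\preceq A$ and
$$K_1=PK+O_1(\delta),\qquad K_2=P\bar K+O_1(\delta).\tag{11}$$

*Step 2: The interference at receiver 2 has nearly maximal entropy.* Let $\theta_0=1/(2\|S\|+1)$. For $0<\theta\le\theta_0$, the matrix $R=\theta SB^{-1}$ has norm at most 1, and $RU=\theta SU_1+cRU_2$. The two parts of Lemma 1 give
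$$\Phi(\theta SU_1)\le\Delta+O(\theta^4P^2N).\tag{12}$$
Taking $\theta=\delta$, we obtain
$$\frac{2J(\delta SU_1)}N\ge\delta^2\tau(SK_1S)-\frac{2\Delta}N-O(\delta^4).\tag{13}$$

*Step 3: The output of receiver 2.* Apply Lemma 2 with $X=cU_2$, $W=\theta_0SU_1$ and $\rho=\delta/\theta_0$. Then $X+c(\rho W+Z)$ has the law of $cY_2$. By (10) and (12), $\tau(\Gamma)=O(P^2)$.

The MMSE matrix is dominated by the linear MMSE matrix, so
$$0\preceq Q\preceq\hat Q:=K_2(I+K_2)^{-1}\preceq I.$$
Write $\hat Q=Q_K+E$. Then $\|E\|\le1$. Also $E=(I+P\bar K)^{-1}(K_2-P\bar K)(I+K_2)^{-1}$, so $\|E\|_1=O(\delta)$ by (11). Consequently,
$$\tau(Q\Gamma)\le\tau(\hat Q\Gamma)\le P\|A\|\,\tau(\Gamma)+\tau\big[|E|(4I+2K_W)\big]=O(P^3).$$
The last step uses $K_W=O(P)+O_1(\delta)$, which follows from (11).

We have $h(cY_2)=h(Y_2)+N\log c$, $\ 2(1-c)=\delta^2$ and $c^2-1-2\log c=O(\delta^4)$. Lemma 2 therefore gives
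$$\frac2N\big[h(Y_2)-h(cU_2+Z)\big]\le\delta^2\tau(SK_1S)+\delta^2\tau\big[Q(I-SK_1S)\big]+O(P^9).\tag{14}$$

*Step 4: Combining the bounds.* Substitute (9), (13) and (14) in (8). The terms in $\Delta$ cancel, leaving
$$\frac{2\mathcal I}N\le\tau\log(I+PA)+\delta^2\Psi(K_1,K_2,Q)+O(P^9).$$
By (11) and $\|Q\|\le1$, we can replace $K_1,K_2$ in $\Psi$ by $PK,P\bar K$ at a cost of $O(\delta)$. For small $P$ we have $I-PSKS\succeq0$, so replacing $Q$ by $\hat Q$ can only increase $\Psi$. Replacing $\hat Q$ by $Q_K$ costs another $O(\delta)$. Since $\delta=P^3$, equation (5) gives (7). ∎

## III. The Uncomputability of the 2 User Interference Channel

Can $C_\Sigma$ be approximated from the channel matrices by some algorithm? By Theorem 1, such an algorithm would also approximate $V$. We show that $V$ is too expressive for this to be possible.

For a graph $\mathcal G$ with vertices $1,\dots,M$ and edge set $\mathcal E$, define
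$$F(p)=\sum_j\tau(p_j)-2\sum_{\{j,k\}\in\mathcal E}\tau(p_jp_k),\qquad\omega(\mathcal G)=\sup_pF(p).$$
The supremum is over all $n$ and all real $n\times n$ orthogonal projections $p_1,\dots,p_M$. The construction has two parts:

1. No algorithm approximates $\omega(\mathcal G)$.
2. For suitable $S$ and $L$, the value $V$ determines $\omega(\mathcal G)$ to any desired accuracy.

The first part uses the following result. A *game* consists of finite sets $\mathcal X$ and $\{1,\dots,m\}$, a distribution $\mu$ on $\mathcal X^2$, and a predicate $w(x,y,a,b)\in\{0,1\}$. A *strategy* is a family of orthogonal projections $q_{xa}$ on a finite-dimensional complex space, with $\sum_aq_{xa}=I$ for every $x$. Its value is
$$\sum_{x,y,a,b}\mu(x,y)\,w(x,y,a,b)\,\tau(q_{xa}q_{yb}).$$
There is an algorithm that turns any Turing machine into a game with this property: if the machine halts, some strategy has value 1, and otherwise every strategy has value at most $1/2$. This is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ [14], in the form given by [15, Theorem 1.1].

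The next lemma uses the game graph of [19] and a rounding argument of a standard kind [20].

**Lemma 3.** *No algorithm, given $\mathcal G$ and a rational $\epsilon>0$, computes $\omega(\mathcal G)$ to within $\epsilon$.*

*Proof.* Given a game, take as vertices the pairs $(x,a)$, omitting those with $\mu(x,x)>0$ and $w(x,x,a,a)=0$. Set $p_{xa}=0$ for omitted pairs. Join distinct vertices that share the same $x$. For $x\ne y$, join $(x,a)$ and $(y,b)$ whenever $\mu(x,y)>0$ and $w(x,y,a,b)=0$.

With $\sigma_x=\sum_ap_{xa}$, expanding the square gives
$$F(p)=|\mathcal X|-\sum_x\|I-\sigma_x\|_2^2-2{\sum}'\tau(p_{xa}p_{yb}),\tag{15}$$
where the last sum is over edges with $x\neq y$. Every subtracted term is nonnegative.

Suppose the machine halts. Take a strategy of value 1 and view its projections as real matrices of twice the size. All subtracted terms vanish, so $\omega=|\mathcal X|$.

Conversely, suppose $F(p)\ge|\mathcal X|-\epsilon$ with $\epsilon\le1$. In this paragraph and the next, constants depend only on $m$. Fix $x$ and drop it from the notation. We have
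$$\sum_{a\ne b}\|p_ap_b\|_2^2=\tau[\sigma(\sigma-I)]\le m\sqrt\epsilon.$$
Let $\Omega=\sum_aa\,p_a$. Let $q_a$ be the spectral projection of $\Omega$ onto the real numbers whose nearest point in $\{1,\dots,m\}$ is $a$, with ties resolved downward. Then $\sum_aq_a=I$, and
$$\|(I-q_a)p_a\|_2\le2\|(\Omega-aI)p_a\|_2=O(\epsilon^{1/4}).$$

For $b\ne a$ we have $q_a\preceq I-q_b$, so $\|q_ap_b\|_2=O(\epsilon^{1/4})$. The identity
$$q_a-p_a=q_a(I-\sigma)+\sum_{b\ne a}q_ap_b-(I-q_a)p_a$$
now gives $\|q_a-p_a\|_2=O(\epsilon^{1/4})$. By (15) and the choice of omitted pairs, the strategy $q$ has value $1-O(\epsilon^{1/4})$.

Thus we can compute $\epsilon_0>0$ such that $\omega\le|\mathcal X|-\epsilon_0$ if the machine does not halt. Approximating $\omega$ to within $\epsilon_0/3$ would decide the halting problem. ∎

For the second part, let $0<\eta\le1$ and choose
$$A=I,\qquad S=\operatorname{diag}(2,3,\dots,M+1),$$
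$$L_{jj}=\eta^2(1-\deg j),\qquad L_{jk}=\begin{cases}\eta|j-k|,&\{j,k\}\in\mathcal E,\\0,&\text{for other }j\ne k.\end{cases}\tag{16}$$

**Lemma 4.** *For the choice (16), $MV=\eta^2\omega(\mathcal G)+O(\eta^3)$, with a constant computable from $M$.*

*Proof.* Split $K$ into $n\times n$ blocks $K_{jk}$, one block row for each carrier. Expanding (2) gives
$$\begin{aligned}Mv(K)={}&-\sum_j(S_{jj}^2-1)\,\tau\big[(K-K^2)_{jj}\big]-\sum_{j<k}(k-j)^2\|K_{jk}\|_2^2\\&+\sum_jL_{jj}\tau(K_{jj})+2\sum_{j<k}L_{jk}\tau(K_{jk}).\end{aligned}\tag{17}$$
Given projections $p_j$, put $t_{jk}=p_j(I-p_k)+(I-p_j)p_k$. Then $t_{kj}=t_{jk}^T$, and
$$\tau(t_{jk})=\|t_{jk}\|_2^2=\tau(p_j)+\tau(p_k)-2\tau(p_jp_k).$$
It follows that
$$\sum_j(1-\deg j)\tau(p_j)+\sum_{\{j,k\}\in\mathcal E}\|t_{jk}\|_2^2=F(p).\tag{18}$$

*Lower bound.* Let $\Pi=\operatorname{diag}(p_1,\dots,p_M)$. Let $R$ be the symmetric block matrix with $R_{jk}=t_{jk}/|j-k|$ on edges and zero blocks elsewhere. Then $\Pi R\Pi=0$ and $R=\Pi R+R\Pi$. The antisymmetric matrix $\Theta=R\Pi-\Pi R$ therefore satisfies $\Theta\Pi-\Pi\Theta=R$. Hence
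$$K=e^{\eta\Theta}\,\Pi\,e^{-\eta\Theta}=\Pi+\eta R+O(\eta^2)$$
is a projection. The first sum in (17) vanishes. Each edge contributes $\eta^2\|t_{jk}\|_2^2+O(\eta^3)$ to the two off-diagonal sums, and each other pair contributes $O(\eta^4)$. By (18), $Mv(K)=\eta^2F(p)+O(\eta^3)$.

*Upper bound.* We may assume $v(K)\ge0$. Put
$$e=\sum_j\tau[(K-K^2)_{jj}],\qquad b^2=\sum_{j<k}\|K_{jk}\|_2^2.$$
Equation (17) gives $3e+b^2\le O(\eta)b+O(\eta^2)$. Thus $b=O(\eta)$ and $e=O(\eta^2)$. Since $K-K^2\succeq0$, all of its blocks are $O_1(\eta^2)$. Every product of two off-diagonal blocks of $K$ is also $O_1(\eta^2)$.

The diagonal blocks of $K-K^2$ now show that $\tau(K_{jj}-K_{jj}^2)=O(\eta^2)$. Let $p_j$ be the spectral projection of $K_{jj}$ for $[\frac12,1]$. Then $K_{jj}=p_j+O_1(\eta^2)$. The off-diagonal blocks show that
$$K_{jk}=p_jK_{jk}+K_{jk}p_k+O_1(\eta^2),\qquad j\ne k.$$
Multiply this relation by $p_j$ on the left and $p_k$ on the right, and then do the same with $I-p_j$ and $I-p_k$. We find that $p_jK_{jk}p_k$ and $(I-p_j)K_{jk}(I-p_k)$ are both $O_1(\eta^2)$. Therefore
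$$\tau(K_{jk})=\tau(K_{jk}t_{jk}^T)+O(\eta^2).$$

By Cauchy-Schwarz, an edge with $j<k$ contributes to (17) at most
$$-(k-j)^2\|K_{jk}\|_2^2+2\eta(k-j)\|K_{jk}\|_2\|t_{jk}\|_2+O(\eta^3)\le\eta^2\|t_{jk}\|_2^2+O(\eta^3).$$
Dropping the remaining nonpositive terms and using (18) gives $Mv(K)\le\eta^2F(p)+O(\eta^3)$. ∎

We can now state the main result.

**Theorem 2.** *No algorithm, given a 2 user Gaussian interference channel with rational channel matrices and rational SNR, returns a number within one nat of its sum capacity. For any fixed $\epsilon>0$, this remains true when the channel is required to satisfy*

- *$H_{22}=I$ and $H_{12}=cI$ with $0<c<1$;*
- *$H_{21}$ is diagonal and $\|H_{21}\|\le\epsilon$;*
- *$\|H_{11}-I\|\le\epsilon$ and $\mathrm{SNR}\le\epsilon M$.*

*The same conclusion holds when each transmitter has its own power constraint.*

*Proof.* Suppose such an algorithm exists. Placing $r$ copies of a channel in parallel, with power $r\,\mathrm{SNR}$, multiplies the sum capacity by $r$. Indeed, one use of the new channel is $r$ uses of the old one. This operation preserves the listed restrictions. So the algorithm can be used to approximate $C_\Sigma$ to any accuracy.

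Given $\mathcal G$ and a target accuracy, first choose a rational $\eta$ using Lemma 4, and then a rational $P$ using Theorem 1. Since $A=I$, a scaling of the inputs turns (1) into the rational channel
$$H_{11}=B,\quad H_{12}=cI,\quad H_{21}=\delta S,\quad H_{22}=I,\quad\mathrm{SNR}=MP.$$
For small $P$ it meets the restrictions. Theorem 1 and Lemma 4 give
$$\frac{2C_\Sigma-M\log(1+P)}{\eta^2P^8}=\omega(\mathcal G)+O(\eta)+O(P/\eta^2).$$
The constants are computable, so we could approximate $\omega(\mathcal G)$ to the target accuracy. This contradicts Lemma 3.

Finally, let $C(P_1,P_2)$ be the sum capacity under individual power constraints. Then $C_\Sigma$ is the supremum of $C(P_1,P_2)$ over $P_1+P_2=\mathrm{SNR}$. The function $C$ is nondecreasing, and time sharing with silence gives $C(\lambda P_1,\lambda P_2)\ge\lambda C(P_1,P_2)$ for $0\le\lambda\le1$. Hence, for $k>2$,
$$\Big(1-\frac2k\Big)C_\Sigma\le\max_{0\le i\le k}C\Big(\frac ik\mathrm{SNR},\frac{k-i}k\mathrm{SNR}\Big)\le C_\Sigma.$$
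The interference-free capacities give a computable upper bound on $C_\Sigma$. An algorithm for $C(P_1,P_2)$, made arbitrarily accurate by taking copies, would therefore give one for $C_\Sigma$. ∎

The construction has a simple interpretation. Receiver 1 forces the two users to divide the signal space between them. The weak link to receiver 2 makes this division nearly respect the carriers, so user 1 chooses a subspace $p_j$ of the $n$ time slots on each carrier $j$. The ICI then rewards the users when the subspaces on adjacent vertices of $\mathcal G$ are orthogonal.

These subspaces play the role of the measurements in a nonlocal game, and the length of the symbol extension plays the role of the dimension of the entangled state. The difficulty is thus present in the simplest schemes, which use Gaussian codebooks and treat interference as noise. The converse in Theorem 1 shows that no other code avoids it.

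## IV. Outerbounds and Separate Coding for the 2 User Channel

Theorem 2 limits every approach to the converse that can be evaluated numerically. This includes multiple access outerbounds of the kind proposed in [1], and genie-aided bounds optimized over Gaussian side information.

**Corollary 1.** *Suppose an algorithm, given any rational channel in the class of Theorem 2, lists valid upper bounds on its sum capacity. Then for some channel in the class, every listed bound exceeds the sum capacity by at least one nat.*

*Proof.* By Fano's inequality and random coding, $C_\Sigma$ is the supremum of $\mathcal I/n$ over all $n$ and all independent finitely supported inputs that meet the power constraint. By continuity, rational points and rational probabilities suffice. These inputs can be enumerated and their values of $\mathcal I$ computed, so $C_\Sigma$ can be approached from below.

If the corollary were false, we could run both procedures until an upper bound and a lower bound differed by less than one nat. This contradicts Theorem 2. ∎

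In particular, the sum capacity is not given by Gaussian Han-Kobayashi coding over any symbol extension whose length is computable from the channel. Theorem 2 excludes only formulas that can be evaluated. It says nothing against expressions with unbounded auxiliary alphabets, such as the one recently given for the broadcast channel [21].

When $L$ is diagonal, the channel (1) is parallel. We close with two such examples.

*Example 1:* Let $M=1$, $A=1$, $L=0$ and $S=s$. Then $v(K)=(1-s^2)\tau(K-K^2)$, so $V=\frac14\max(1-s^2,0)$. At order $P^8$, simultaneous transmission is best for $s^2<1$ and time division is best for $s^2>1$. The squared cross gains sum to $1+\delta^2(s^2-1)+O(\delta^4)$, so the threshold agrees with the quarter-disk condition of [8]. On a single carrier, $V$ is elementary.

*Example 2:* Let $M=2$, $A=\operatorname{diag}(1,2)$, $S=\operatorname{diag}(2,1)$ and $L=0$. For small $P$, both cross links are weak on both carriers. Take $n=1$ and
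$$K=\frac12\begin{bmatrix}1&\sqrt2\\ \sqrt2&2\end{bmatrix}.$$
Then $U_1$ is sent along $[1\ \ \sqrt2]^T$ and $U_2$ along $[1\ \ {-\sqrt2}]^T$. At receiver 2 the interference arrives along $[2\ \ \sqrt2]^T$, which is orthogonal to the desired signal. We get $v(K)=1/8$, and so
$$C_\Sigma\ge\tfrac12\log\det(I+PA)+\tfrac18P^8-O(P^9).$$

Now allow arbitrary separate codes on the two carriers, with any power allocation. The covariance $K_1$ is then block diagonal, and so is the matrix $K$ constructed in Step 1 of the converse. For such a matrix,
$$v(K)=\tfrac12\sum_{j=1}^2(1-S_{jj}^2)\,\tau\big[K_{jj}(A_{jj}I-K_{jj})\big]\le0.$$
By (7), separate coding achieves at most $\frac12\log\det(I+PA)+O(P^9)$. The channel is therefore inseparable for all small $P$, although neither receiver in the joint scheme decodes any interference.

## V. Conclusion

We determined the sum capacity of a family of 2 user Gaussian interference channels, up to the first order at which interference management matters. The answer is a beamforming problem over symbol extensions of unbounded length, and this problem is rich enough to encode the halting problem. The 2 user Gaussian interference channel with vector inputs therefore has no computable capacity characterization, single-letter or otherwise, even to within a constant gap independent of the dimension.

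Two restrictions of the result remain. Our channels need a nonzero amount of ICI on one direct link, although it can be arbitrarily small. We do not know whether the capacity of exactly parallel 2 user channels is computable. Theorem 1 suggests studying $V$ with $A$, $S$ and $L$ all diagonal, and Example 2 shows that this case does not reduce to the individual carriers. Also, the dimension $M$ grows with the instance. Computability for a fixed $M$, and in particular for $M=1$, is not settled here.
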